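\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb D}
\newcommand{\KP}{\mathrm{KP}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\su}{\subset}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}

\begin{document}

\title[Nondegenerate Furstenberg sets and projections]{Furstenberg sets with nondegenerate sections and a sharp form of Bourgain's projection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

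\keywords{Hausdorff dimension, affine subspaces, Furstenberg sets, orthogonal projections}
\subjclass[2020]{28A78, 28A80, 68Q30}

\begin{abstract}
Let $B\su\R^n$ meet every member of an $s$-dimensional family of $k$-planes in an $\al$-dimensional set which does not concentrate near $(k-1)$-planes. We find the best lower bound for the Hausdorff dimension of $B$, for all $n$, $k$, $\al$ and $s$. For hyperplanes and $\al\le1$ the result is a continuum version of the incidence theorem of Elekes and T\'oth.

We also find the optimal exponent in Bourgain's projection theorem in every dimension. For instance, if $K\su\R^n$ is analytic and $\nu$ is an $\al$-dimensional measure on the sphere, $\al\le1$, with some power decay near great subspheres, then $\nu$-almost every projection of $K$ to a line has dimension at least $\min\{\frac{\dim K}{n-1},\frac{\dim K+\al}{n},1\}$.
\end{abstract}

\maketitle

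\section{Introduction and statements of the main results}

How small can a set $B\su\R^n$ be, if it meets each member of an $s$-dimensional family of $k$-planes in a set of dimension at least $\al$? Throughout, $\dim$ stands for Hausdorff dimension. For lines in the plane the question goes back to Furstenberg and Wolff \cite{Wo}. It was answered by Ren and Wang \cite{RW}, building on the work of Orponen and Shmerkin \cite{OS}: the smallest value of $\dim B$ is $\al+\min\{s,\frac{s+\al}2,1\}$.

For general $n$ and $k$, H\'era \cite{Hera} proved that $\dim B\ge\al+\frac{s}{k+1}$ if $\al>k-1$. Her conjecture on unions of $k$-planes was confirmed by Zahl \cite{Za} for lines and by Gan \cite{Ga1} in general. Over prime fields Gan \cite{Ga2} reduced the whole problem to the planar case. For hyperplanes in $\R^n$, sharp bounds were recently obtained by Cs\"ornyei and Stull \cite{CS} when $\al>n-2$, and by Nie \cite{Ni}.

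H\'era also observed that her bound breaks down when $\al\le k-1$, because many $k$-planes can share one section lying in a $(k-1)$-plane. In this range the unrestricted problem is governed by configurations in which the sections do not span their planes. Discrete geometry meets the same obstruction, and removes it by counting only nondegenerate planes. Elekes and T\'oth \cite{ET} proved that $N$ points of $\R^n$ determine
\begin{equation}\label{et}
O\big(N^n/r^{n+1}+N^{n-1}/r^{n-1}\big)
\end{equation}
hyperplanes which contain at least $r$ of the points, with only a small proportion of these in any lower-dimensional flat.

Nondegeneracy is also the hypothesis of Bourgain's projection theorem \cite{Bo}. If $K\su\R^n$ is analytic, $0<\dim K<n$, and a measure on $S^{n-1}$ has power decay near great subspheres, then projections of $K$ to lines in typical directions have dimension at least $\frac{\dim K}n+\ep$, with a small unspecified $\ep>0$. He \cite{He} extended this to projections of higher rank. For $n=2$ the optimal $\ep$ is given by \cite{RW}. For $n\ge3$, sharp estimates for the set of all exceptional directions are known \cite{CCL}, but they give nothing for direction sets of dimension at most $n-2$ once $\dim K\le 1$. Sharp results under a local form of the non-concentration hypothesis are the subject of \cite{OS2,CSWZ}. As far as we know, the optimal exponent under Bourgain's global hypothesis has not been determined for any $n\ge3$.

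In this paper we solve the nondegenerate Furstenberg problem for all parameters, and we determine this exponent. The only deep result that we use is the planar theorem of Ren and Wang.

The results and the examples showing their sharpness are in Sections \ref{mainn} and \ref{proj}. Section \ref{prep} contains a discretized statement and the tools for proving it, and Section \ref{main} contains the main argument. The proofs of its two principal lemmas are postponed to Sections \ref{sinc} and \ref{sflat}. Two counting lemmas are proved in Section \ref{scount}.

\subsection{Notation and definitions}
Let $1\le k<n$ and $m=n-k$. The space of $k$-dimensional affine subspaces of $\R^n$, with any of its usual metrics, is $A(n,k)$. We write $H_r$ for the $r$-neighborhood of $H$, $\aff$ for the affine hull, and $\mathcal H^s_\infty$ for Hausdorff content. Logarithms are to base $2$.

\begin{defin}
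Let $P$ be a $k$-plane. A probability measure $\nu$ with compact support in $P$ is an \emph{$(\al,\ka)$-measure} if for some constant $C$,
\begin{equation}\label{nd}
\nu(B(x,r))\le Cr^\al\quad\text{and}\quad \nu(H_r)\le Cr^\ka
\end{equation}
for all $x$, all $r>0$ and all $(k-1)$-planes $H\su P$. On a sphere we use the same definition with great subspheres $H$ of codimension one. A set $A\su P$ is \emph{$\al$-nondegenerate} if for each $0<\al'<\al$ there is $\ka>0$ such that $A$ contains the support of an $(\al',\ka)$-measure.
\end{defin}

The exponent $\ka$ may be arbitrarily small, and it will not appear in the bounds. If $\al>k-1$, then by Frostman's lemma every Borel subset of $P$ of dimension at least $\al$ is $\al$-nondegenerate.

Given $0<\al\le k$ and $0<s\le(k+1)m$, put
$$j=\lceil\al\rceil-1,\qquad \si=\al-j\in(0,1],\qquad d=k-j,$$
and write $s=(k+1)i+\tau$ with an integer $i\ge0$ and $0<\tau\le k+1$. We define
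\begin{equation}\label{Phi}
\Phi(s)=i+\min\Big\{\frac\tau d,\ \frac{\tau+\si}{d+1},\ 1\Big\},\qquad\Phi(0)=0.
\end{equation}
This is a continuous function of $\al$ and $s$, and $\Phi(s)\ge\frac s{k+1}$.

\subsection{The main result and its sharpness}\label{mainn}

\begin{theorem}\label{thm1}
Let $0<\al\le k$, $B\su\R^n$ and $\emptyset\ne E\su A(n,k)$. If $B\cap P$ is $\al$-nondegenerate in $P$ for every $P\in E$, then
$$\dim B\ge\al+\Phi(\dim E).$$
\end{theorem}

No measurability of $B$ or $E$ is needed, and $C$ and $\ka$ may depend on $P$.

\begin{remark}
For hyperplanes and $\al\le1$ the theorem reads
$$\dim B\ge\al+\min\Big\{\frac s{n-1},\frac{s+\al}n,1\Big\},\qquad s=\dim E.$$
The first two terms correspond to the two terms of \eqref{et}. Without nondegeneracy, $\dim B$ can equal $\al$ for all $s\le n-2$. The case $d=1$, $m=1$ of the theorem is covered by \cite{RW,CS,Ni}, and for unions of whole planes the bound is that of \cite{Za,Ga1}. Our main concern is the range $\al\le k-1$, that is, $d\ge2$.
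\end{remark}

\begin{proposition}\label{sharp}
For all $n,k,\al,s$ as above and all $\eta>0$ there are $B$ and $E$ satisfying the assumptions of Theorem \ref{thm1}, with $\dim E\ge s$ and $\dim B\le\al+\Phi(s)+\eta$.
\end{proposition}

\begin{proof}
We call a Cartesian power of an interval, or of a self-similar Cantor subset of $\R$, a regular product. Its natural measure satisfies \eqref{nd} with some $\ka>0$. If the minimum in \eqref{Phi} is $1$, let $B=A\times\R^{i+1}\times\{0\}$ with a regular product $A\su\R^k$ of dimension $\al$, and let $E$ consist of the graphs of all affine maps $\R^k\to\R^{i+1}\times\{0\}$.

Otherwise we use a lattice construction of Jarn\'ik type. If the minimum is $\tau/d$, let $e=d-1$ and let $\beta>0$ be small, or $\beta=0$ if $e=0$. In the remaining case $\si<1$, and we let $e=d$, $\beta=\si$. In both cases $\tau<e+1$. Put $g=\frac{\tau+\beta}{e+1}$. Take a sequence $\de_l$ tending to $0$ sufficiently fast, and let
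$$Q_l=\lfloor\de_l^{-\tau/(e+1)}\rfloor,\qquad R_l=\de_l^{-\beta/(e+1)}.$$
The set $K$ of those $M\in[0,1]^{e+1}$ that are within $\de_l$ of $Q_l^{-1}\Z^{e+1}$ for all $l$ has dimension $\tau$, see \cite[Chapter 8]{Fa}.

If $e=0$, let $T=\R^0$. If $e\ge1$, we construct $T\su[0,1]^e$ in stages. Consider the balls of radius $\de_l$ centered at the points $p/q$, where $q\in[R_l,2R_l]$ is prime and $p\in\{1,\dots,q-1\}^e$. At stage $l$ we keep those which lie in a ball of the previous stage, and we divide the mass of that ball equally among them. There are $\approx R_l^{e+1}/\log R_l$ points $p/q$. Counting for each $q$ separately, the proportion of them in a slab of width $r$ is $\lesssim r+R_l^{-1}$, and the proportion in a ball of radius $r\ge R_l^{-1}$ is $\lesssim r^e$. Points with different $q$ have first coordinates $\gtrsim R_l^{-2}$ apart. So for $\de_l\le r\le R_l^{-1}$ the proportion in a ball is
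$$\lesssim(1+rR_l^2)R_l^{-e-1}\log R_l\lesssim r^\beta\log R_l.$$
Since $\de_l$ decreases rapidly, the limit measure on $T$ is a $(\beta',\frac\beta{2e+2})$-measure for every $\beta'<\beta$.

Let $A\su\R^{k-e}$ be a regular product of dimension $\al-\beta$; this factor is absent if $e=k$. Then $T\times A$ is $\al$-nondegenerate. For $M\in K$ write $M(t)=M_0+M_1t_1+\dots+M_et_e$. If $t$ lies in the ball around $p/q$, then $M(t)$ is within $O(\de_l)$ of $(qQ_l)^{-1}\Z$. So for $t$ in this ball all the values $M(t)$ are covered by $O(Q_lR_l)=O(\de_l^{-g})$ intervals of length $\de_l$. Hence
$$B=\{(t,a,M(t),y,0): t\in T,\ a\in A,\ M\in K,\ y\in\R^i\}$$
has dimension at most $\al+g+i$. Let $E$ consist of the graphs of the maps $(t,a)\mapsto(M(t),L(t,a),0)$, where $M\in K$ and $L\colon\R^k\to\R^i$ is any affine map. Then $\dim E\ge\tau+(k+1)i=s$, and each member of $E$ meets $B$ in a set containing a graph over $T\times A$.
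\end{proof}

\subsection{Results for projections}\label{proj}
For $\theta\in S^{n-1}$ let $\pi_\theta(x)=x\cdot\theta$.

\begin{theorem}\label{thm2}
Let $0<\al\le n-1$, $\ka>0$, and let $\nu$ be an $(\al,\ka)$-measure on $S^{n-1}$. Put $d=n-\lceil\al\rceil$ and $\si=\al-\lceil\al\rceil+1$. If $K\su\R^n$ is analytic and $\dim K=s$, then
$$\dim\pi_\theta(K)\ge\min\Big\{\frac sd,\ \frac{s+\si}{d+1},\ 1\Big\}\qquad\text{for $\nu$-almost every }\theta.$$
No larger function of $n$, $\al$ and $s$ has this property.
\end{theorem}

The right-hand side is $\Phi(s)$ for $k=n-1$. The last assertion follows from the proof of Proposition \ref{sharp}: project $K\times\{0\}$ in the directions of the vectors $(1,t,a)$ with $t\in T$, $a\in A$, and use the continuity of $\Phi$ in $\al$.

\begin{remark}
In the main range, $\al\le1$ and $(n-1)\al\le s\le n-\al$, the best gain in Bourgain's theorem that is valid for all $\ka>0$ is therefore $\ep=\al/n$. The discretized form of the theorem holds with the same exponent, see Theorem \ref{disc}(ii). We do not determine the best bound for a prescribed value of $\ka$.
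\end{remark}

\section{The proofs of the theorems, preparatory tools}\label{prep}

\subsection{Discretization}
Let $\de=2^{-N}$ and $\G_q=\de\Z^q\cap[-1,1]^q$. We identify an affine map $M\colon\R^k\to\R^m$ with its $m(k+1)$ coefficients.

\begin{theorem}\label{disc}
Given $n,k,\al,s$ and $\ka,\eta>0$, there is $\ep>0$ such that the following holds for all small $\de$. Let $\la$ be a probability measure on $\G_{m(k+1)}$, and for each $M$ in its support let $\nu_M$ be a probability measure on $\G_k$. Assume that for $\de\le r\le1$, all centers and all hyperplanes $H\su\R^k$,
$$\la(B(\cdot,r))\le\de^{-\ep}r^s,\qquad\nu_M(B(\cdot,r))\le\de^{-\ep}r^\al,\qquad\nu_M(H_r)\le\de^{-\ep}r^\ka.$$
Let $X_t\su\R^m$, $t\in\G_k$, be finite sets such that
\begin{equation}\label{inc}
\sum_M\la(M)\,\nu_M\{t:\dist(M(t),X_t)\le\de^{1-\ep}\}\ge\de^\ep.
\end{equation}
Then
\begin{enumerate}
\item[(i)] $\sum_t|X_t|\ge\de^{-\al-\Phi(s)+\eta}$;
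\item[(ii)] if $\nu_M$ does not depend on $M$, then $\max_t|X_t|\ge\de^{-\Phi(s)+\eta}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm1} from Theorem \ref{disc}]
We may assume $\dim E>0$. Fix $\al'<\al$ and $0<s'<\dim E$. By countable stability and a linear change of coordinates, we can pass to a subfamily with $\mathcal H^{s'}_\infty(E)>0$ and the following properties. Each $P\in E$ is the graph of an affine map with coefficients in $[-1,1]$. The set $B\cap P$ contains the graph over the support of an $(\al',\ka)$-measure $\nu_P$ on $[-1,1]^k$. Finally, $C$ and $\ka$ are independent of $P$.

Cover $B$ by dyadic cubes of side at most $2^{-N_0}$, with $N_0$ large. Let $E_N$ consist of those $P$ for which the cubes of side $2^{-N}$ cover $\nu_P$-mass at least $N^{-2}$ of this graph. The sets $E_N$, $N\ge N_0$, cover $E$, so $\mathcal H^{s'}_\infty(E_N)\gtrsim N^{-2}$ for some $N$. Apply Frostman's lemma \cite{Ma} to the union of the $\de$-cubes meeting $E_N$, and move the mass of each cube to a member of $E_N$. We get a probability measure $\la$ with $\la(B(\cdot,r))\lesssim N^2r^{s'}$ for $r\ge\de$. After rounding to the grid, Theorem \ref{disc}(i) shows that the cover has $\gtrsim\de^{-\al'-\Phi(s')+\eta}$ cubes of side $\de$, where $\Phi$ is taken with $\al'$. Thus $\dim B\ge\al'+\Phi(s')-\eta$, and the theorem follows by continuity.
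\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} from Theorem \ref{disc}]
Let $k=n-1$, $0<s'<s$ and $u<\Phi(s')$. We may assume that $K\su[-1,1]^n$ is compact and carries an $s'$-Frostman probability measure $\la$. The set of $\theta$ with $\mathcal H^u_\infty(\pi_\theta K)=0$ is Borel. Suppose that it has positive measure. Restrict $\nu$ to a compact part of it on which, after permuting coordinates, $\theta$ is parallel to $(1,t)$ with $t\in[-1,1]^k$. We regard the points of $K$ as affine functions of $t$.

For each $t$ cover $\{M(t):M\in K\}$ by finitely many open intervals of dyadic lengths at most $2^{-N_0}$, with $\sum|I|^u\le1$. Each cover serves a neighborhood of $t$, so the choice can be made Borel. For some $N\ge N_0$, the pairs $(M,t)$ for which $M(t)$ lies in an interval of length $\de=2^{-N}$ have $\la\times\nu$-measure at least $N^{-2}$. In each $\de$-cube choose a $t$ which nearly maximizes the $\la$-measure of these $M$, and use the centers of its intervals of length $\de$ for the whole cube. After rounding we obtain \eqref{inc} with $|X_t|\le\de^{-u}$. This contradicts Theorem \ref{disc}(ii).
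\end{proof}

\subsection{Complexity}
We prove Theorem \ref{disc} by contradiction, along a sequence of counterexamples. We use Kolmogorov complexity to avoid repeated pigeonholing, as in \cite{LS,CS}.

From now on all objects depend on a parameter $N$ running through a sequence that tends to infinity, and $\de=2^{-N}$. Limits, $o(1)$ terms and the words ``for large $N$'' refer to a fixed nonprincipal ultrafilter. For each $N$ an oracle is given. A \emph{datum} is a binary string of length $O(N)$. Let $\KP$ denote prefix complexity relative to the oracle, and put
$$h(X\mid Y)=\lim\frac{\KP(X\mid Y)}N,\qquad I(X:Y\mid W)=h(X\mid W)-h(X\mid Y,W).$$
In the words ``computable'' and ``enumerable'' we always allow $o(N)$ extra bits of input. The following facts are standard and hold uniformly in the oracle \cite{LV}.

\begin{enumerate}
\item[(K1)] We have $h(X,Y\mid W)=h(X\mid W)+h(Y\mid X,W)$. Adding conditions or enlarging the oracle does not increase $h$. If $X$ is computable from $Y$, then $h(X\mid Y)=0$. Consequently $h$ and $I$ obey the basic identities and inequalities of Shannon entropy and mutual information.
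\item[(K2)] Fewer than $2^{b+1}$ strings satisfy $\KP(\cdot\mid Y)\le b$, and they are enumerable from $Y$ and $b$. If $X$ belongs to a set of size at most $\de^{-c}$ which is enumerable from $Y$, then $h(X\mid Y)\le c$.
\end{enumerate}

A \emph{vector} is a point $x\in\R^q$ with $|x|\le2^{o(N)}$. For $0\le u\le1$ let $x[u]$ be the dyadic cube of side $2^{-\lfloor uN\rfloor}$ containing $x$. Inside $h$ and $I$ we abbreviate $x[1]$ to $x$. The function $u\mapsto h(x[u]\mid W)$ is Lipschitz and vanishes at $0$. If $f$ is computable from $W$ and has Lipschitz constant $2^{o(N)}$ on a ball of radius $2^{-o(N)}$ around $x$, then $h(f(x)[u]\mid x[u],W)=0$ for all $u$. In this situation we say that $x$ \emph{determines} $f(x)$ over $W$. The analogue of a Frostman exponent is
$$D(x\mid W)=\inf_{0<u\le1}\frac{h(x[u]\mid W)}u.$$

Every statement proved in this setting can be applied \emph{over $W$}, by adding $W$ to the oracle. It can also be applied \emph{at precision $u$}, by replacing $N$ with $\lfloor uN\rfloor$. An assumption $D(x\mid y)\ge\xi$ remains valid at precision $u$, since $y[u]$ is computable from $y[1]$.

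Let $\nu$ be a probability measure on $\G_q$ which is part of the oracle. (Its weights can be made rational by changing them by factors of at most $2$.) Put $w(t)=\lim N^{-1}\log(1/\nu(t))$. The coding theorem and Kraft's inequality give the next two facts.

\begin{enumerate}
\item[(K3)] If $t\in S$, where $S$ is enumerable from $Y$ and $\nu(S)\le\de^c$, then $h(t\mid Y)\le w(t)-c$. In particular $h(t)\le w(t)$.
\item[(K4)] For any $Y$, every set of measure $\de^{o(1)}$ contains a point $t$ with $h(t\mid Y)=w(t)$. We call such a point \emph{$\nu$-random over $Y$}.
\end{enumerate}

A point that is random for the uniform measure is called \emph{generic}. If $V$ is generic over $Y$, then $I(V:Y)=0$. So conditioning on $V$ does not change the complexities of data computable from $Y$.

We finish with a simple way of choosing a scale.

\begin{lemma}\label{scale}
Let $z$ be a vector with $D(z)\ge s$, let $X$ be a datum, and let $\xi\ge0$. Then there is $r\in[0,1]$ such that
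$$I(X:z[r])\ge(s-\xi)r\quad\text{and}\quad h(z[r+u]\mid z[r],X)\ge\xi u\quad(0\le u\le1-r).$$
\end{lemma}

\begin{proof}
Let $r$ minimize $h(z[r]\mid X)-\xi r$. Comparing with $0$ gives $h(z[r]\mid X)\le\xi r$, which implies the first inequality. Comparing with $r+u$ gives the second.
\end{proof}

\section{The proof of Theorem \ref{disc}, main argument}\label{main}

H\'era's bound comes from counting $(k+1)$-tuples of points in a plane. We count $d$-tuples instead. If few planes pass through a typical tuple, there must be many points. If many do, we project from $d-1$ of the points, as Elekes and T\'oth did, and arrive at a configuration with $\al>k-1$. Lemma \ref{scale} lets us use the first alternative at coarse scales and the second at fine scales.

We need two lemmas. The first is an incidence estimate for $\al>k-1$, in which we assume a lower bound for the planes \emph{through the given point}.

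\begin{lemma}\label{planes}
Let $i,j\ge0$ be integers and $\si,\ga\in(0,1]$. Let $M(t)=a+Lt$ be an affine map $\R^{j+1}\to\R^m$, let $t\in\R^{j+1}$ and $x=(t,M(t))$. If
$$D(t\mid M)\ge j+\si\quad\text{and}\quad D(L\mid x)\ge(j+1)i+\ga,$$
then $I(x:M)\ge i+\min\{\si+\ga,1\}$.
\end{lemma}

The second says that projecting from random points of a nondegenerate measure loses no dimension. Write $\hat t=(1,t)$. Points $t_1,\dots,t_e\in\G_k$ are in \emph{general position} if $|\hat t_1\wedge\dots\wedge\hat t_e|\ge\de^{o(1)}$. We regard $\aff(t_1,\dots,t_e)$ as a vector, namely the matrix of the orthogonal projection onto the span of the $\hat t_l$. A tuple is \emph{$\nu$-independent} if each entry is $\nu$-random over the previous ones. Equivalently, $h(t_1,\dots,t_e)=\sum w(t_l)$. So the property passes to permutations and to subtuples.

\begin{lemma}\label{flats}
Let $\nu$ be a probability measure on $\G_k$, contained in the oracle, which satisfies \eqref{nd} for $r\ge\de$ with $C=\de^{-o(1)}$. Let $0\le e\le k$. Then every $\nu$-independent tuple $(t_1,\dots,t_{e+1})$ is in general position, and
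$$D\big(\aff(t_1,\dots,t_{e+1})\mid t_1,\dots,t_e\big)\ge\min\{\al,k-e\}.$$
\end{lemma}

The proofs are in Sections \ref{sinc} and \ref{sflat}. The next proposition uses Lemma \ref{planes} only for $j=\lceil\al\rceil-1$, and does not use Lemma \ref{flats}. This will matter in Section \ref{sinc}.

\begin{proposition}\label{key}
Let $M\colon\R^k\to\R^m$ be affine with $D(M)\ge s>0$. Let $t_1,\dots,t_d\in\G_k$ be in general position, $F=\aff(t_1,\dots,t_d)$ and $x_l=(t_l,M(t_l))$. Write $t_{\ne l}$ for $(t_p)_{p\ne l}$. If $D(F\mid M,t_{\ne l})\ge\al$ for each $l$, then
$$h(x_1,\dots,x_d)\ge\sum_{l=1}^dh(t_l\mid M,t_{\ne l})+d\,\Phi(s).$$
\end{proposition}

\begin{proof}
Write $s=(k+1)i+\tau$ as before. Fix $\ga\in(0,1]$ and put
$$\xi=(j+1)i+\ga,\qquad\Gamma=i+\min\{\si+\ga,1\},\qquad X=(x_1,\dots,x_d).$$
Apply Lemma \ref{scale} to $M$, $X$ and $\xi$, and let $r$ be the resulting scale. We claim that for each $l$, with $W=(M[r],x_{\ne l})$,
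\begin{equation}\label{claim}
I(x_l:M\mid W)\ge\Gamma(1-r).
\end{equation}

We may assume $r<1$. Let $M^*$ be a corner of the cube $M[r]$, and let $\ti M=2^{\lfloor rN\rfloor}(M-M^*)$, viewed as a linear map on $\R^{k+1}$. Given $M[r]$, the cubes $\ti M[u]$ and $M[r+u]$ carry the same information. Moreover, $\ti M\hat t_p$ can be computed to precision $1-r$ from $x_p$ and $M[r]$.

Let $U$ be the span of the $\hat t_p$ with $p\ne l$. Then $\dim U^\perp=j+2$. Identify $U^\perp$ with $\R^{j+2}$ by an orthonormal basis computable from $t_{\ne l}$. After permuting this basis we can write
$$\hat t_l=\sum_{p\ne l}c_p\hat t_p+c\,(1,t'),\qquad t'\in[-1,1]^{j+1}.$$
By general position, $|c_p|$ and $|c|^{-1}$ are at most $2^{o(N)}$. Let $M'$ be the affine map $y\mapsto\ti M(1,y)$ on $\R^{j+1}$, let $L'$ be its linear part, and put $x'=(t',M'(t'))$. Since
$$M'(t')=c^{-1}\Big(\ti M\hat t_l-\sum_{p\ne l}c_p\ti M\hat t_p\Big),$$
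the point $x'$ can be computed to precision $1-r$ from $x_l$ and $W$.

We check the assumptions of Lemma \ref{planes} for $M'$ and $x'$, at precision $1-r$ and over $W$. First, $t'$ determines $F$ over $W$, while $M'$ and $W$ are computable from $M$ and $t_{\ne l}$. So $D(t'\mid M',W)\ge\al=j+\si$. Second, $W$ gives the restriction of $\ti M$ to $U$, and $L'$ and $x'$ give its restriction to $U^\perp$. Hence for $u\le1-r$,
$$h(L'[u]\mid x'[1-r],W)\ge h(M[r+u]\mid M[r],X)\ge\xi u.$$
Lemma \ref{planes} gives $I(x'[1-r]:M'[1-r]\mid W)\ge\Gamma(1-r)$, and \eqref{claim} follows.

By \eqref{claim}, $h(x_l\mid M[r],x_{\ne l})\ge\Gamma(1-r)+h(t_l\mid M,t_{\ne l})$. Therefore
\begin{align*}
h(X)&=I(X:M[r])+h(X\mid M[r])\\
&\ge(s-\xi)r+\sum_lh(x_l\mid M[r],x_{\ne l})\\
&\ge\sum_lh(t_l\mid M,t_{\ne l})+\min\{s-\xi,\ d\,\Gamma\}.
\end{align*}
Since $s-\xi=di+\tau-\ga$, the last minimum equals $d\,(i+\min\{\frac{\tau-\ga}d,\si+\ga,1\})$. If $\tau\le d\si$, let $\ga\to0$. Otherwise take $\ga=\min\{\frac{\tau-d\si}{d+1},1\}$. In both cases we obtain $d\,\Phi(s)$.
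\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Suppose that (i) or (ii) fails for some $\eta>0$ along a sequence with $N\to\infty$ and $\ep\to0$. Round the sets $X_t$ to $\de\Z^m$ and put them in the oracle. In case (ii) add the common measure $\nu_M$ as well. Let $S_M$ be the set of $t$ appearing in \eqref{inc}. The maps $M$ with $\nu_M(S_M)\ge\de^\ep/2$ have $\la$-measure at least $\de^\ep/2$.

By (K2), for each of the $N+1$ possible side lengths, the maps $M$ with $\KP(M[u])<suN-b$ have $\la$-measure $\lesssim2^{-b}\de^{-\ep}$. Taking $b=2\ep N+2\log N$, we find $M$ with $D(M)\ge s$ and $\nu_M(S_M)\ge\de^{o(1)}$.

Enlarge the oracle temporarily by $M$ and $\nu_M$. By (K4) there is a $\nu_M$-independent tuple $t_1,\dots,t_d\in S_M$. Apply Lemma \ref{flats} to its permutations, with $e=d-1$, noting that $k-e=j+1\ge\al$. Returning to the original oracle, we see that the points are in general position and
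$$D(F\mid M,t_{\ne l})\ge\al,\qquad h(t_l\mid M,t_{\ne l})\ge w(t_l)\ge\al.$$
By Proposition \ref{key} and subadditivity, $h(x_l)\ge w(t_l)+\Phi(s)$ for some $l$.

But $M(t_l)$ is within $\de^{1-o(1)}$ of $X_{t_l}$. If (i) fails, (K2) gives $h(x_l)\le\al+\Phi(s)-\eta$. If (ii) fails, then $h(t_l)\le w(t_l)$ by (K3), so $h(x_l)\le w(t_l)+\Phi(s)-\eta$. Either way we have a contradiction.
\end{proof}

\section{The proof of Lemma \ref{planes}}\label{sinc}

We use the theorem of Ren and Wang, and Marstrand's projection and slicing theorems, in the following forms. Both lemmas are proved in Section \ref{scount}.

\begin{lemma}\label{rw}
Let $a,b,t\in\R$, $\ell=(a,b)$ and $x=(t,a+tb)$. If $D(\ell)\ge\xi>0$ and $D(t\mid\ell)\ge\si>0$, then
$$I(x:\ell)\ge\min\Big\{\xi,\frac{\xi+\si}2,1\Big\}.$$
\end{lemma}

For $1\le i<q$ and an $i\times(q-i)$ matrix $V$, define $\Pi_V\colon\R^{q-i}\times\R^i\to\R^i$ by $\Pi_V(z',z'')=z''+Vz'$.

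\begin{lemma}\label{marstrand}
Let $z\in\R^q$ with $D(z)\ge\xi$, and let $V$ be generic over $z$. Then $D(\Pi_Vz\mid V)\ge\min\{\xi,i\}$. If $\xi\ge i$, then also $D(z\mid\Pi_Vz,V)\ge\xi-i$.
\end{lemma}

We first treat $j=0$. The induction on the codimension follows the idea of Gan's argument over prime fields \cite{Ga2}.

\begin{lemma}\label{lines}
Let $a,b\in\R^m$, $t\in\R$, $\ell=(a,b)$ and $x=(t,a+tb)$. Let $i\ge0$ be an integer and $\si,\ga\in(0,1]$. If $D(t\mid\ell)\ge\si$ and $D(b\mid x)\ge i+\ga$, then $I(x:\ell)\ge i+\min\{\si+\ga,1\}$.
\end{lemma}

\begin{proof}
Suppose first that $m=1$, so that $i=0$. Put $\xi=D(\ell)\ge\ga$ and $\varphi=\min\{\xi,\frac{\xi+\si}2,1\}$. Lemma \ref{rw} at precision $u$ gives
$$h(\ell[u])=I(x[u]:\ell[u])+h(\ell[u]\mid x[u])\ge(\varphi+\ga)u.$$
Hence $\xi\ge\varphi+\ga$, and in particular $\varphi\ne\xi$. If $\varphi=\frac{\xi+\si}2$, then $\xi\ge\si+2\ga$, and so $\varphi\ge\si+\ga$. Thus $I(x:\ell)\ge\varphi\ge\min\{\si+\ga,1\}$.

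In general we use induction on $i$. For a linear map $\Pi$ on $\R^m$ write $\Pi\ell=(\Pi a,\Pi b)$ and $\Pi x=(t,\Pi a+t\,\Pi b)$. Below, $V$ is generic over $(x,\ell)$ and is added to the oracle. This affects neither the assumptions nor the conclusion.

If $m>i+1$, take $\Pi=\Pi_V\colon\R^m\to\R^{i+1}$. Lemma \ref{marstrand} over $x$ gives $D(\Pi b\mid x)\ge i+\ga$. So $\Pi\ell$ and $\Pi x$ satisfy the assumptions, and $I(x:\ell)\ge I(\Pi x:\Pi\ell)$. We may therefore assume $m=i+1$. This settles the case $i=0$.

For $i\ge1$ take $\Pi=\Pi_V\colon\R^{i+1}\to\R^i$. By Lemma \ref{marstrand} over $x$,
$$D(\Pi b\mid x)\ge i,\qquad D(b\mid x,\Pi b)\ge\ga.$$
The first inequality and the induction hypothesis, with $i-1$ and $1$ in place of $i$ and $\ga$, give $I(\Pi x:\Pi\ell)\ge i$.

Now let $\ell'=(a_1,b_1)$ and $x'=(t,a_1+tb_1)$ be formed from the first coordinates. Over $\Pi\ell$ the number $b_1$ determines $b$, and $(x',\Pi\ell)$ is computable from $(x,\Pi b)$. Hence $D(b_1\mid x',\Pi\ell)\ge\ga$. Also $D(t\mid\ell',\Pi\ell)\ge\si$. The case $m=1$ over $\Pi\ell$ gives $I(x':\ell'\mid\Pi\ell)\ge\min\{\si+\ga,1\}$. Finally,
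$$I(x:\ell)=I(x:\Pi\ell)+I(x:\ell\mid\Pi\ell)\ge I(\Pi x:\Pi\ell)+I(x':\ell'\mid\Pi\ell).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{planes}]
We use induction on $j$, the case $j=0$ being Lemma \ref{lines}. Let $j\ge1$. We slice along a generic line through $t$; slicing is also used for hyperplanes in \cite{CS}. Choose $V\in\G_j$ generic over $(x,M)$, and put $v=(1,-V)\in\R^{j+1}$.

We first show that
\begin{equation}\label{Lv}
D(Lv\mid x,V)\ge i+\ga.
\end{equation}
The map $y\mapsto L(1,-y)$ is an affine map $\R^j\to\R^m$ whose coefficients are those of $L$, up to sign. Apply Proposition \ref{key} to it over $x$, with
$$k=\al=j,\qquad d=1,\qquad s=(j+1)i+\ga,\qquad t_1=V.$$
This is legitimate, because for these parameters the proposition uses Lemma \ref{planes} only with $j-1$ in place of $j$. Here $D(V\mid L,x)=j$ and $\Phi(s)=i+\ga$. At precision $u$ we get
$$h(V[u],(Lv)[u]\mid x)\ge ju+(i+\ga)u,$$
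so $h((Lv)[u]\mid V[u],x)\ge(i+\ga)u$. By genericity $I(V:L\mid V[u],x)=0$, so we may replace $V[u]$ by $V$ in the condition. This proves \eqref{Lv}.

Let $y=\Pi_Vt\in\R^j$ and $W=(V,y)$. If $t^{(1)}$ is the first coordinate of $t$, then $t=(0,y)+t^{(1)}v$. Put
$$\ell=(M(0,y),Lv),\qquad x'=(t^{(1)},M(t)).$$
Then $x'$ lies on the line $\ell$. Lemma \ref{marstrand} over $M$ gives $D(t\mid M,W)\ge\si$, and hence $D(t^{(1)}\mid\ell,W)\ge\si$. The pairs $(x',W)$ and $(x,V)$ are computable from each other, so $D(Lv\mid x',W)\ge i+\ga$ by \eqref{Lv}. Lemma \ref{lines} over $W$ now yields
$$I(x:M)=I(x:M\mid V)\ge I(x:M\mid W)\ge I(x':\ell\mid W)\ge i+\min\{\si+\ga,1\}.$$
In the first inequality we used that $y$ is computable from $x$ and $V$.
\end{proof}

\section{The proof of Lemma \ref{flats}}\label{sflat}

Lemma \ref{flats} is a version of the radial projection theorems of Orponen, Shmerkin and Wang \cite{OSW} and of Ren \cite{Re}. See also \cite{BOZ} for flats spanned by several points. We give a direct proof of the form that we need. The bootstrapping in Step 2 is modeled on \cite{OSW}.

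Let $(t_1,\dots,t_e,t)$ be independent, with $e\le k$. For fixed $c>0$, the $\de^c$-neighborhood of $\aff(t_1,\dots,t_e)$ has measure at most $\de^{c\ka-o(1)}$. By (K3) it does not contain $t$. By induction on $e$, independent tuples of length at most $k+1$ are in general position. Also by (K3), $h(t\mid t[u])\le w(t)-\al u$, so $D(t)\ge\al$.

For $0\le e\le k$ put
$$\rho_e=\min\Big\{\al,\ \inf D\big(\aff(t_1,\dots,t_e,t)\mid t_1,\dots,t_e\big)\Big\},$$
where the infimum is over all independent $(e+1)$-tuples. Then $\rho_0=\al$ and $\rho_k=0$. We have to show that $\rho_e\ge\min\{\al,k-e\}$.

\medskip
\noindent\emph{Step 1. For $1\le e\le k-1$ we have $2\rho_e\ge\rho_{e-1}+\rho_{e+1}$.}

Fix an independent tuple $(t_1,\dots,t_e,t)$, and fix $u\in(0,1]$ and $\ep>0$. Write
$$Y=(t_1,\dots,t_{e-1}),\qquad F=\aff(Y,t_e,t),\qquad c=h(F[u]\mid Y,t_e).$$
Consider the set of $t'\in\G_k\setminus\aff(Y,t)$ such that
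$$\KP\big(\aff(Y,t',t)[u]\mid Y,t'\big)\le(c+\ep)N.$$
It is enumerable from $(Y,t)$, and it contains $t_e$, which is random over $(Y,t)$. By (K3) it has measure $\de^{o(1)}$. By (K4) it contains a point $t'$ which is random over $(Y,t_e,t)$. The tuple $(Y,t_e,t',t)$ is independent and has $e+2\le k+1$ entries, so it is in general position. Put
$$W=(Y,t_e,t'),\qquad F'=\aff(Y,t',t),\qquad F^-=\aff(Y,t),\qquad F^+=\aff(W,t).$$
Over $W$, each of $F$ and $F'$ determines $F^+$, and together they determine $F^-=F\cap F'$. Submodularity gives
$$2c+\ep\ge h(F[u]\mid W)+h(F'[u]\mid W)\ge h(F^-[u]\mid W)+h(F^+[u]\mid W).$$
The last term is at least $\rho_{e+1}u$. Since $I(t:t_e,t'\mid Y)=0$, the term before it equals $h(F^-[u]\mid Y)\ge\rho_{e-1}u$. Letting $\ep\to0$ completes Step 1.

\medskip
\noindent\emph{Step 2. Let $1\le e\le k-1$ and $q=k-e$. It is impossible that}
$$q-1<\rho_e<\min\{q,\rho_{e-1}\}.$$

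Suppose that this holds. Choose $\si\in(0,1]$ so small that
$$\rho'=\min\{\rho_{e-1}-\si,\ \rho_e+\si,\ q\}>\rho_e.$$
Take any independent tuple $(Y,t_e,t)$, and let $F$ be as in Step 1. We work over $Y$. Projection from $\aff(Y)$ maps into a projective space of dimension $q+1$; for $e=1$ no projection is needed. It sends $t$ to a point $x$, and $F$ to a line $\ell$ through $x$. In one of boundedly many standard affine charts we have $x=(y,a+yb)$ and $\ell=(a,b)$, with bounded $y\in\R$ and $a,b\in\R^q$. The point $x$ and the flat $\aff(Y,t)$ determine each other, and so do $\ell$ and $F$. Using the definition of $\rho_e$ with the roles of $t$ and $t_e$ exchanged, we get
\begin{equation}\label{xb}
D(x)\ge\rho_{e-1},\qquad D(b\mid x)\ge\rho_e.
\end{equation}

We claim that \eqref{xb} implies $I(x:\ell)\ge\rho'$. Apply Lemma \ref{scale} to the vector $x$, the datum $\ell$ and the exponent $\si$. We obtain $r$ such that $I(x[r]:\ell)\ge(\rho_{e-1}-\si)r$ and $h(x[r+u]\mid x[r],\ell)\ge\si u$ for $u\le1-r$.

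If $r<1$, dilate the cube $x[r]$ to unit size. The images $\ti x=(\ti y,\ti a+\ti yb)$ and $\ti\ell=(\ti a,b)$ can be computed over $x[r]$, to precision $1-r$, from $x$ and from $\ell$ respectively. At this precision and over $x[r]$ we have $D(\ti y\mid\ti\ell)\ge\si$ and $D(b\mid\ti x)\ge\rho_e$. Lemma \ref{lines} with $i=q-1$ and $\ga=\rho_e-i$ gives
$$I(x:\ell\mid x[r])\ge\min\{\rho_e+\si,q\}(1-r).$$
Adding the two estimates proves the claim.

The claim applies at every precision $u$. Since $I(t:t_e\mid Y)=0$, we obtain
$$h(F[u]\mid Y,t_e)\ge I(t:F[u]\mid Y,t_e)=I(t:F[u],t_e\mid Y)\ge I(x[u]:\ell[u]\mid Y)\ge\rho'u.$$
The tuple was arbitrary and $\rho'\le\al$, so $\rho_e\ge\rho'$. This is a contradiction.

\medskip
\noindent\emph{Step 3. Conclusion.}

Suppose that $\rho_e<\min\{\al,k-e\}$ for some $e$, and take the largest such $e$. Then $1\le e\le k-1$. By Step 1 the sequence $(\rho_e)$ is concave. As $\rho_e<\rho_0$, it follows that $\rho_{e-1}>\rho_e>\rho_{e+1}$. In particular $\rho_{e+1}<\al$, so $\rho_{e+1}\ge k-e-1$ by the maximality of $e$. Thus
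$$k-e-1<\rho_e<\min\{k-e,\rho_{e-1}\},$$
contrary to Step 2. This proves Lemma \ref{flats}. \qed

\section{The proofs of two counting lemmas}\label{scount}

In both proofs we pass from a single object to the set of all objects whose complexities are no larger, a device from \cite{HRSV}. Lemma \ref{marstrand} is the usual energy argument in this language; compare \cite{LS}.

A finite set $\mathcal P$ of dyadic $\de$-squares is a \emph{$(\de,\xi,C)$-set} if every ball of radius $r\in[\de,1]$ meets at most $Cr^\xi|\mathcal P|$ of them. A dyadic $\de$-square $T\su[-1,1]\times\R$ defines a \emph{$\de$-tube}, the union of the lines whose pair (slope, intercept) lies in $T$. We identify the tube with the square.

\begin{theorem}[Ren--Wang, {\cite[Theorem 4.1]{RW}}]\label{RW}
Let $0<\si\le1$, $0<\xi\le2$ and $\eta>0$. There is $\ep_0>0$ such that the following holds for all small $\de$. Let $\mathcal P$ be a $(\de,\xi,\de^{-\ep_0})$-set of squares in $[0,1)^2$. For each $p\in\mathcal P$ let $\mathcal T(p)$ be a $(\de,\si,\de^{-\ep_0})$-set of $J$ tubes meeting $p$. Then
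$$\Big|\bigcup_{p\in\mathcal P}\mathcal T(p)\Big|\gtrsim J\,\de^{-\min\{\xi,\frac{\xi+\si}2,1\}+\eta}.$$
\end{theorem}

\begin{proof}[The proof of Lemma \ref{rw}]
Necessarily $\xi\le2$ and $\si\le1$. After dilations by factors $2^{o(N)}$ and a translation, we may assume that $(b,a)\in[0,1)^2$ and $|t|<1$. The point $(b,a)$ lies on the line with slope $-t$ and intercept $a+tb$. So $\ell$ corresponds to a square and $x$ to a tube meeting it.

Fix $\eta>0$, a small $\ep>0$, and a finite $\ep$-dense set $\mathcal U\su[0,1]$ containing $0$. Let $\mathcal S$ be the set of all intersecting pairs $(p,T)$ of a square in $[0,1)^2$ and a tube such that, for all $u\in\mathcal U$,
\begin{align*}
\KP(T)&\le(h(x)+\ep)N,\\
\KP(p\mid p[u])&\le(h(\ell)-\xi u+\ep)N,\\
\KP(T\mid p,T[u])&\le(h(x\mid\ell)-\si u+\ep)N.
\end{align*}
By the assumptions and the chain rule, our pair belongs to $\mathcal S$ for large $N$. As $\mathcal S$ is enumerable, (K2) gives $|\mathcal S|\ge\de^{-h(\ell,x)+\ep}$.

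By the conditions with $u=0$, there are $\lesssim\de^{-h(\ell)-\ep}$ squares, and each occurs with $\lesssim\de^{-h(x\mid\ell)-\ep}$ tubes. Hence at least $\de^{-h(\ell)+3\ep}$ squares occur with at least $J=\lceil\de^{-h(x\mid\ell)+3\ep}\rceil$ tubes each. Let $\mathcal P$ be the set of these squares, and keep $J$ tubes for each. The conditions for the other values of $u$ show, by (K2), that $\mathcal P$ is a $(\de,\xi,\de^{-O(\ep)})$-set and each $\mathcal T(p)$ is a $(\de,\si,\de^{-O(\ep)})$-set. In total there are $\lesssim\de^{-h(x)-\ep}$ tubes. If $\ep$ is small enough, Theorem \ref{RW} gives
$$h(x)+\ep\ge h(x\mid\ell)-3\ep+\min\Big\{\xi,\frac{\xi+\si}2,1\Big\}-\eta.$$
Let $\ep\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{marstrand}]
We show that for $0\le u\le v\le1$,
\begin{equation}\label{mm}
h\big(z[u],(\Pi_Vz)[v]\mid V\big)\ge\mu:=\min_{u\le r\le v}\big(\xi r+i(v-r)\big).
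\end{equation}
With $u=0$ this is the first assertion. With $v=1$ and $\xi\ge i$ we have $\mu=i+(\xi-i)u$, and the second assertion follows because $h(\Pi_Vz\mid V)\le i$.

For $y\in\R^q\setminus\{0\}$ and $\rho\ge\de$, the proportion of grid matrices $V$ with $|\Pi_Vy|\le\rho$ is $\lesssim(\rho/|y|)^i$, provided that $|y|\lesssim1$. Indeed, if $y=(y',y'')$ and $|y'|$ is much smaller than $|y|$, then $|\Pi_Vy|\gtrsim|y|$ for all $V$. Otherwise we vary the column of $V$ that multiplies the largest coordinate of $y'$.

Fix $\ep>0$ and put $c=h(z[v])$. Let $\mathcal Z$ be the set of dyadic cubes $Q\su z[u]$ of the same size as $z[v]$ such that $\KP(Q\mid Q[r])\le(c-\xi r+\ep)N$ for all $r$ in a finite $\ep$-dense subset of $[u,v]$ containing $u$. This set is enumerable from $z[u]$ and contains $z[v]$. For every $r\in[u,v]$, a ball of radius $\de^r$ meets at most $\de^{-c+\xi r-O(\ep)}$ of its members.

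Let $\mathcal N(V)$ be the number of $Q\in\mathcal Z$ whose center $z_Q$ satisfies $|\Pi_V(z_Q-z)|\le C\de^v$, where $C$ is a large constant. Splitting according to the dyadic size of $|z_Q-z|$, we find that the average of $\mathcal N(V)$ is at most $\de^{-c+\mu-O(\ep)}$. The matrices for which $\mathcal N(V)$ exceeds this bound by a factor $\de^{-\ep}$ form a set of density at most $\de^\ep$, which is enumerable from $z$. By (K3) our generic $V$ is not among them.

Given $V$, $z[u]$ and $(\Pi_Vz)[v]$, we can enumerate the cubes of $\mathcal Z$ whose image under $\Pi_V$ meets $(\Pi_Vz)[v]$. There are at most $\mathcal N(V)$ of them, and $z[v]$ is one. Hence
$$h\big(z[v]\mid z[u],(\Pi_Vz)[v],V\big)\le c-\mu+O(\ep).$$
Since $h(z[v]\mid V)=c$, the chain rule gives \eqref{mm} as $\ep\to0$.
\end{proof}

\end{document}
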